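# Entire hypersurfaces of constant σₖ curvature in Minkowski space: convexity, uniqueness and classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1\le k\le n$, we prove that every entire $k$-admissible spacelike hypersurface of constant $\sigma_k$ curvature in $\mathbb R^{n,1}$ is convex and is determined by its curvature and its domain of dependence. We assume no completeness, curvature bound or asymptotic regularity. This answers questions of Ren–Wang–Xiao and Bayard–Seppi, and completes the classification of entire hypersurfaces of constant negative scalar curvature in every dimension. More generally, entire weak solutions correspond bijectively to lower semicontinuous functions on the sphere. Every regular domain of rank at least $k$ is canonically foliated by analytic convex hypersurfaces of constant $\sigma_k$ curvature. The method also gives a canonical weak $\sigma_k$ curvature flow from arbitrary entire initial data.

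## 1. Introduction

Let $n\ge2$ and give $\mathbb R^{n,1}$ the metric $|dx|^2-dx_{n+1}^2$. An *entire spacelike hypersurface* is the graph of a $C^2$ function $u:\mathbb R^n\to\mathbb R$ with $|Du|<1$. Its principal curvatures $\kappa_i$ are the eigenvalues of $D^2u/\sqrt{1-|Du|^2}$ relative to $I-Du\otimes Du$. It is *$k$-admissible* if $\kappa\in\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We study the equation
$$H_k(\kappa):=\binom nk^{-1}\sigma_k(\kappa)=\tau^{-k},\qquad \tau>0. \tag{1}$$
The hyperboloid $u=\sqrt{\tau^2+|x|^2}$ is a solution.

The asymptotic data of a 1-Lipschitz function $u$ are recorded by
$$\varphi_u(\xi)=\sup_x\,(x\cdot\xi-u(x)),\qquad \xi\in\mathbb S^{n-1}.$$
Let $\mathcal P$ be the set of lower semicontinuous functions $\varphi:\mathbb S^{n-1}\to\mathbb R\cup\{+\infty\}$ that are not identically $+\infty$. For $\varphi\in\mathcal P$ put
$$V_\varphi(x)=\max_\xi\,(x\cdot\xi-\varphi(\xi)),\qquad \mathcal D_\varphi=\{x_{n+1}>V_\varphi(x)\}.$$
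The *rank* of $\varphi$ is the dimension of the affine hull of $\{\varphi<\infty\}$. The sets $\mathcal D_\varphi$ of rank at least one are the *regular domains*, and those of rank one are the *wedges*. If $u$ is spacelike and $\varphi_u$ has rank at least one, then $\mathcal D_{\varphi_u}$ is the domain of dependence of its graph [BS, §2]. The *cosmological time* $T(X)$ of $X\in\mathcal D_\varphi$ is the supremum of the Lorentzian distances to $X$ from points of $\mathcal D_\varphi$ in its past.

### Previous results

A classification was known in two cases.

- For $k=1$, Treibergs [T] proved convexity. After work of Choi–Treibergs [CT], Bonsante–Seppi–Smillie [BSS2] showed that solutions correspond bijectively to regular domains.
- For $n=k=2$, solutions correspond to regular domains other than wedges [BSS1].

For $k=2$ and general $n$, Bayard–Seppi [BS] proved existence in every regular domain other than a wedge. They proved uniqueness for finite continuous $\varphi$, and obtained foliations of these domains and their products with Euclidean spaces. Wedges were excluded only for $n\le3$. They left open whether nonconvex solutions exist.

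For general $k$, existence was known for $\varphi\in C^2(\mathbb S^{n-1})$ [RWX2], and for certain $C^{2,1}$ data on $C^{1,1}$ subdomains of the sphere [WX1, WX2]. For $k=n$ see also [Li, GJS, BaSc] and the nonexistence example in [BF].

Ren–Wang–Xiao [RWX1] asked whether every entire solution is convex. They proved this for admissible solutions with $k=n-1$ and bounded principal curvatures. The principal curvatures need not be bounded [GJS].

### Results

For $|p|<1$ and a symmetric matrix $M$, let $\kappa$ be the principal curvatures determined by $Du=p$ and $D^2u=M$. Set $F(p,M)=H_k(\kappa)^{1/k}$ if $\kappa\in\Gamma_k$, and $F(p,M)=0$ otherwise.

**Definition.** A 1-Lipschitz function $u:\mathbb R^n\to\mathbb R$ is a *subsolution* of (1) if $F(Df,D^2f)\ge1/\tau$ at every point where a $C^2$ function $f$ with $|Df|<1$ touches $u$ locally from above. It is a *supersolution* if $F(Df,D^2f)\le1/\tau$ wherever such an $f$ touches $u$ locally from below. A *weak solution* is both.

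Admissible classical solutions are weak solutions.

**Theorem A.** *Let $1\le k\le n$.*

1. *For each $\tau>0$, the map $u\mapsto\varphi_u$ is a bijection from the weak solutions of (1) onto $\mathcal P$. Write $U_{\varphi,\tau}$ for the solution with data $\varphi$.*
2. *$U_{\varphi,\tau}(x)$ is convex, jointly in $(x,\tau)$.*
3. *The part $\Sigma_\tau$ of its graph that lies in $\mathcal D_\varphi$ is real-analytic and spacelike. It solves (1) classically, and*
$$0\le\kappa_i\le C(n)\,\tau^{k-1}\,T^{-k}\quad\text{on }\Sigma_\tau .$$
4. *If $\operatorname{rank}\varphi<k$, then $U_{\varphi,\tau}=V_\varphi$. If $\operatorname{rank}\varphi\ge k$, then the $\Sigma_\tau$ foliate $\mathcal D_\varphi$: they are the level sets of a concave time function from $\mathcal D_\varphi$ onto $(0,\infty)$.*

By uniqueness, the foliation is invariant under the isometries of $\mathcal D_\varphi$. It therefore descends to the flat spacetimes that are quotients of $\mathcal D_\varphi$.

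**Corollary B.**

1. *Every entire $k$-admissible spacelike solution of (1) is convex. Its domain of dependence has rank at least $k$ and, together with $\tau$, determines it. Its principal curvatures are bounded if and only if $T$ has a positive lower bound on it.*
2. *Fix $S<0$. Up to time reversal, the entire spacelike hypersurfaces of scalar curvature $S$ in $\mathbb R^{n,1}$ correspond bijectively, through their domains of dependence, to the regular domains other than wedges. As $S$ varies, they foliate each such domain.*

For $k\ge3$, the graph of $U_{\varphi,\tau}$ can meet $\partial\mathcal D_\varphi$, so weak solutions are unavoidable. The next theorem shows that $C^1$ data prevent this and that Lipschitz data do not.

**Theorem C.** *Let $k\ge3$ and $\varphi\in\mathcal P$.*

1. *Suppose that $E=\{\varphi<\infty\}$ is a compact $C^1$ submanifold of $\mathbb S^{n-1}$, possibly with boundary, of dimension at least $k-1$, and that $\varphi|_E$ is $C^1$. Then every $\Sigma_\tau$ is an entire spacelike hypersurface.*
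2. *Suppose that $\partial\mathcal D_\varphi$ contains a flat spacelike $(n-1)$-disc of radius $8\tau$. Then no entire admissible spacelike solution of (1) has domain of dependence $\mathcal D_\varphi$. This applies to the Lipschitz function $\varphi(\xi)=8\tau|(\xi_1,\dots,\xi_{n-1})|$. It applies for every $\tau$ if $\{\varphi<\infty\}$ has an isolated point.*

Finally, consider the flow with normal speed $H_k^{\alpha/k}$, where $\alpha>0$:
$$u_t=G(Du,D^2u):=\sqrt{1-|Du|^2}\;F(Du,D^2u)^\alpha. \tag{2}$$
Wang–Xiao [WX3] ask whether it can be solved from any entire strictly convex spacelike hypersurface, and whether the rescaled solution tends to the hyperboloid. For a class of initial data with $u_0-|x|$ bounded, they construct solutions whose asymptotic data move with $t$ and whose limits are other self-expanders. We answer both questions for weak solutions (defined in §8) whose asymptotic data stay fixed. Put $a(t)=((1+\alpha)t)^{1/(1+\alpha)}$.

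**Theorem D.** *For every 1-Lipschitz $u_0$ there is a unique continuous weak solution of (2) that starts at $u_0$, is nondecreasing in $t$, and has $\varphi_{u(\cdot,t)}=\varphi_{u_0}$ for all $t\geq 0$.*

*Suppose that $u_0(\lambda x)/\lambda\to C(x)$ as $\lambda\to\infty$, which holds whenever $u_0$ is convex. Then $u(a(t)x,t)/a(t)$ converges locally uniformly to a weak self-expander depending only on $C$. This limit is the unit hyperboloid if and only if $C(x)=|x|$.*

We do not prove that this flow is smooth.

### Method

There are two main new ingredients. The first is a comparison principle that needs no control at infinity beyond $\varphi_u$ (§3). The second is a curvature estimate that uses the support function as a cutoff (§5).

Besides standard viscosity theory [CIL] and elliptic regularity, we use two existence theorems.

**(E1)** [RWX2, Theorem 1]. For $\varphi\in C^2(\mathbb S^{n-1})$, equation (1) has a smooth entire spacelike solution with all $\kappa_i>0$ and $u(x)-|x|+\varphi(x/|x|)\to0$ as $|x|\to\infty$.

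**(E2)** [BS, Theorem 1.1]. For every $S<0$, every regular domain other than a wedge is the domain of dependence of an entire spacelike hypersurface of scalar curvature $S$.

We use (E2) only in Corollary B(2).

## 2. Preliminaries

The following are standard properties of $\Gamma_k$.

- **(F1)** $F$ is continuous and nondecreasing in $M$. If $F(p,M)>0$, $N\ge0$ and $N\ne0$, then $F(p,M+N)>F(p,M)$.
- **(F2)** If $|p|\le\theta<1$, $M\le\Lambda I$ and $F(p,M)>0$, then $|M|\le C(n,\theta,\Lambda)$. This holds because $\sigma_1>0$ on $\Gamma_k$.
- **(F3)** $F(p,M)=0$ if $M$ has fewer than $k$ positive eigenvalues. Also, $F(p,M)>0$ if $M\ge0$ has rank at least $k$.

Subsolutions and supersolutions are preserved by locally uniform limits, and by isometries of $\mathbb R^{n,1}$ that preserve time orientation. Dilation by $\lambda$ multiplies $\tau$, $\varphi$ and $T$ by $\lambda$.

We use the following form of Dini's lemma: if continuous functions $g_j$ decrease to $g$ on a compact set, then $\max g_j\downarrow\sup g$. Write $V_u=V_{\varphi_u}$, with $V_u\equiv-\infty$ if $\varphi_u\equiv+\infty$. We always have $V_u\le u$.

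**Lemma 1.** *If $u$ is 1-Lipschitz, then as $r\to\infty$,*
$$u(x+r\xi)-r\ \downarrow\ x\cdot\xi-\varphi_u(\xi),\qquad \max_{|\xi|=1}u(x+r\xi)-r\ \downarrow\ V_u(x).$$
*Moreover, $\varphi_{V_\varphi}=\varphi$ for every $\varphi\in\mathcal P$.*

*Proof.* The quantity $u(x+r\xi)-r$ is nonincreasing in $r$ and is at least $x\cdot\xi-\varphi_u(\xi)$. For any $y$ it is at most $u(y)+|x+r\xi-y|-r$, which tends to $u(y)+(x-y)\cdot\xi$. Taking the infimum over $y$ gives the first limit. Dini's lemma gives the second.

Clearly $\varphi_{V_\varphi}\le\varphi$. Let $m<\varphi(\xi_0)$. For large $s$, lower semicontinuity gives $\varphi(\xi)\ge m-s(1-\xi\cdot\xi_0)$ for all $\xi$. Hence $V_\varphi(s\xi_0)\le s-m$, so $\varphi_{V_\varphi}(\xi_0)\ge m$. ∎

The next lemma is a form of Hawking's distance bound; compare [BSS2].

**Lemma 2.** *If $u$ is a subsolution, then $\varphi:=\varphi_u$ belongs to $\mathcal P$, and*
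$$V_\varphi(y)\le u(y)\le V_\varphi(x)+\sqrt{\tau^2+|y-x|^2}\qquad\text{for all }x,y. \tag{3}$$
*Conversely, if a 1-Lipschitz function $u$ satisfies (3) for some $\varphi\in\mathcal P$, then $\varphi_u=\varphi$.*

*Proof.* Fix $x$, a real number $m>V_u(x)$, and $R>\tau$. By Lemma 1, the function $u(y)-m-\sqrt{R^2+|y-x|^2}$ is negative for large $|y|$. If it had a positive maximum, a hyperboloid with $F=1/R<1/\tau$ would touch $u$ from above. So it is nonpositive everywhere. Letting $m\downarrow V_u(x)$ and $R\downarrow\tau$ shows that $V_u(x)$ is finite and proves (3).

Conversely, the first inequality in (3) gives $\varphi_u\le\varphi$. The second, together with Lemma 1, gives $x\cdot\xi-\varphi_u(\xi)\le V_\varphi(x)$ for all $x$. Hence $\varphi_u\ge\varphi_{V_\varphi}=\varphi$. ∎

## 3. Comparison, existence and stability

The comparison principle of [BSS2] for $k=1$ estimates the Lorentzian distance between two hypersurfaces, and it uses the completeness of hypersurfaces of constant mean curvature. For $k\geq2$ we have neither completeness nor uniform ellipticity. We instead double the variables and use a small hyperboloid as the penalty. At a maximum point this bounds both the slope and the Hessian, however far out the point lies.

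**Theorem 3.** *Let $u$ be a subsolution and $w$ a supersolution of (1). If $w\ge V_u$, then $w\ge u$.*

*Proof.* Scale so that $\tau=1$, and suppose that $u(x_0)-w(x_0)=2\varepsilon>0$. Put
$$f(z)=\sqrt{\varepsilon^2+|z|^2},\qquad \chi(x)=\sqrt{1+|x-x_0|^2}-1 .$$
Then $0\le D^2f\le I/\varepsilon$, $|D\chi|\le1$ and $0\le D^2\chi\le I$. For $\delta>0$ consider
$$\Phi(x,y)=u(y)-w(x)-f(y-x)-\delta\chi(x).$$
We have $\Phi(x_0,x_0)=\varepsilon$. Write $z=y-x$. By (3) and $w\ge V_u$,
$$\Phi(x,y)\le\sqrt{1+|z|^2}-|z|-\delta\chi(x).$$
So $\Phi$ attains its maximum, at a point $(x,y)$ with $|z|\le1/(2\varepsilon)$. In particular $p:=Df(z)$ satisfies $|p|\le\theta<1$, with $\theta$ independent of $\delta$.

Apply the theorem on sums [CIL, Theorem 3.2] with parameter $\varepsilon/2$. It gives symmetric matrices $M,N$ such that
$$(p,M)\in\bar J^{2,+}u(y),\qquad (p,N)\in\bar J^{2,-}(w+\delta\chi)(x),$$
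and
$$M(a,a)-N(b,b)\le\frac2\varepsilon|a-b|^2\qquad\text{for all }a,b\in\mathbb R^n. \tag{4}$$
Since $u$ is a subsolution, $F(p,M)\ge1$. Taking $b=0$ in (4) gives $M\le 2I/\varepsilon$. By (F2), $M$ is bounded independently of $\delta$.

Now take $a=b+sMb$ in (4). For a small $s>0$ independent of $\delta$, we obtain
$$N\ge M+2sM^2+s^2M^3-\frac{2s^2}{\varepsilon}M^2\ge M+sM^2 .$$
For $\delta<1-\theta$, the supersolution property and (F1) then give
$$F\big(p-\delta D\chi(x),\,M+sM^2-\delta I\big)\le1 .$$
Let $\delta\to0$ along a sequence for which $(p,M)$ converges. In the limit,
$$F(p,M+sM^2)\le1\le F(p,M).$$
The second inequality forces $M\neq0$, so this contradicts (F1). ∎

**Proof of Theorem A(1).** By Lemma 2 and Theorem 3, the map is well defined and injective. For surjectivity we use Perron's method.

Fix $\varphi\in\mathcal P$. The graph of $V_\varphi$ has a null support plane at every point, so no spacelike test function touches it from above. Thus $V_\varphi$ is a subsolution. Let $U$ be the supremum of all subsolutions $u$ with $\varphi_u\ge\varphi$. By Lemma 2, $U$ is finite, 1-Lipschitz and satisfies (3). Hence $\varphi_U=\varphi$. As a continuous supremum of subsolutions, $U$ is a subsolution.

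Suppose that $f$ touches $U$ from below at $x_0$, with $|Df|<1$ and $F(Df,D^2f)>1/\tau$ there. For small $\gamma,r>0$, the function
$$\tilde f=f+\gamma\big(r^2/2-|x-x_0|^2\big)$$
is a spacelike classical subsolution on $B_r(x_0)$, and $\tilde f<U$ near $\partial B_r(x_0)$. Replace $U$ by $\max(U,\tilde f)$ in this ball. The result is a 1-Lipschitz subsolution, and by Lemma 1 it has the same asymptotic data. It exceeds $U$ at $x_0$, a contradiction. So $U$ is a weak solution. ∎

**Lemma 4.** *Let $\varphi_j,\varphi\in\mathcal P$. If $V_{\varphi_j}\to V_\varphi$ pointwise and $\tau_j\to\tau>0$, then $U_{\varphi_j,\tau_j}\to U_{\varphi,\tau}$ locally uniformly.*

*Proof.* The functions are 1-Lipschitz and, by (3), locally bounded. Any subsequential limit is a weak solution that satisfies (3) for $\varphi$. By Lemma 2 and uniqueness, it equals $U_{\varphi,\tau}$. ∎

Every $\varphi\in\mathcal P$ is the increasing limit of smooth functions $\varphi_j$. By Dini's lemma and Lemma 4,
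$$V_{\varphi_j}\downarrow V_\varphi,\qquad U_{\varphi_j,\tau}\to U_{\varphi,\tau}. \tag{5}$$
By Lemma 1 and uniqueness, $U_{\varphi_j,\tau}$ is the smooth strictly convex solution given by (E1). Thus *every* weak solution is a limit of smooth convex ones.

## 4. Convexity

Convexity in $x$ follows at once from (5). To prove Theorem A(2), it remains to show joint convexity, and by (5) we may assume that $\varphi$ is smooth.

The gradient of $U_{\varphi,\tau}$ is then a diffeomorphism onto the open unit ball $B$, so its Legendre transform $v_\tau$ is smooth in $B$. It is lower semicontinuous on $\bar B$ and equals $\varphi$ on $\partial B$. By convexity,
$$v_\tau(p)\le|p|\,\varphi(p/|p|)+(1-|p|)\,v_\tau(0),$$
so $v_\tau$ is continuous on $\bar B$.

The radii $1/\kappa_i$ are the eigenvalues of $\sqrt{1-|p|^2}\,\gamma\,D^2v_\tau\,\gamma$, where $\gamma=(I-p\otimes p)^{1/2}$. Equation (1) becomes $F_*(p,D^2v_\tau)=\tau$, where $F_*$ is $(H_n/H_{n-k})^{1/k}$ of these eigenvalues. On positive definite matrices, $F_*(p,\cdot)$ is increasing and concave.

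Fix $\tau_0,\tau_1>0$ and $\lambda\in[0,1]$. Put $\tau_\lambda=(1-\lambda)\tau_0+\lambda\tau_1$ and $g=(1-\lambda)v_{\tau_0}+\lambda v_{\tau_1}$. Then $F_*(p,D^2g)\ge\tau_\lambda$. If $\tau<\tau_\lambda$, it follows that $g-v_\tau$ has no interior maximum, so $g\le v_\tau$. Taking Legendre transforms gives
$$U_{\varphi,\tau}\big((1-\lambda)x_0+\lambda x_1\big)\le(1-\lambda)U_{\varphi,\tau_0}(x_0)+\lambda U_{\varphi,\tau_1}(x_1).$$
Let $\tau\uparrow\tau_\lambda$ and use Lemma 4. ∎

## 5. The curvature estimate

In this section $\tau=1$, and we write $\sigma^i=\partial\sigma_k/\partial\kappa_i$. Concavity inequalities like (7) below go back to Guan–Ren–Wang [GRW]. We give a direct proof of the form we need.

**Lemma 5.** *Let $2\le k\le n$. There is $K=K(n)$ with the following property. Suppose that $\kappa_1\ge\dots\ge\kappa_n>0$, $H_k(\kappa)=1$ and $\kappa_1\ge K$. Then*
$$(k+1)\,\sigma^1\kappa_1\ge(k+\tfrac12)\,\sigma_k, \tag{6}$$
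*and every $\zeta\in\mathbb R^n$ with $\sum_i\sigma^i\zeta_i=0$ satisfies*
$$-D^2\sigma_k(\zeta,\zeta)+\frac2{\kappa_1}\sum_{i>1}\sigma^i\zeta_i^2\ \ge\ \Big(1+\frac1k\Big)\frac{\sigma^1\zeta_1^2}{\kappa_1}. \tag{7}$$

*Proof.* Put $\kappa'=(\kappa_2,\dots,\kappa_n)$, $a=\sigma_{k-1}(\kappa')=\sigma^1$ and $b=\sigma_k(\kappa')/a$. Then
$$\sigma_k=a\,(\kappa_1+b).$$
Since $\kappa_k^k\le\sigma_k\le n^k$, we have $\kappa_k\le n$. Any positive nonincreasing list $\lambda$ of length at most $n$ satisfies $\sigma_j(\lambda)\le n\lambda_j\sigma_{j-1}(\lambda)$, as one sees by removing the smallest factor from each monomial. Hence $0\le b\le n^2$, and (6) follows for large $K$.

Let a dot denote differentiation in the direction $\zeta$. The functions $a^{1/(k-1)}$ and $b$ are concave on the positive cone. Also $\dot\sigma_k=0$, so $\dot a/a=-(\zeta_1+\dot b)/(\kappa_1+b)$. Differentiating $\log\sigma_k=\log a+\log(\kappa_1+b)$ twice gives
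$$-\frac{\ddot\sigma_k}{\sigma_k}\ge\frac1{k-1}\Big(\frac{\dot a}a\Big)^2+\Big(\frac{\zeta_1+\dot b}{\kappa_1+b}\Big)^2=\frac k{k-1}\Big(\frac{\zeta_1+\dot b}{\kappa_1+b}\Big)^2. \tag{8}$$

For $i>1$, let $s_i$ and $t_i$ be $\sigma_{k-2}$ and $\sigma_{k-1}$ of the list $\kappa$ with $\kappa_1$ and $\kappa_i$ deleted. Then
$$0\le\partial_ib\le t_i/a,\qquad t_i\le a,\qquad t_i\le n^2s_i,\qquad \kappa_1s_i\le\sigma^i .$$
Thus $a(\partial_ib)^2\le t_i\le n^2\sigma^i/\kappa_1$. By Cauchy–Schwarz,
$$a\,\dot b^2\le\frac{n^3}{\kappa_1}\sum_{i>1}\sigma^i\zeta_i^2. \tag{9}$$
Put $A=\dfrac k{k-1}\cdot\dfrac{\kappa_1}{\kappa_1+n^2}$ and $B=\dfrac{2\kappa_1}{n^3}$. By (8) and (9), the left side of (7) is at least
$$\frac a{\kappa_1}\Big[A(\zeta_1+\dot b)^2+B\,\dot b^2\Big]\ge\frac a{\kappa_1}\cdot\frac{\zeta_1^2}{A^{-1}+B^{-1}} .$$
As $\kappa_1\to\infty$, the factor $(A^{-1}+B^{-1})^{-1}$ tends to $k/(k-1)$, which exceeds $1+1/k$. ∎

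**Proposition 6.** *Let $\varphi$ be smooth, and let $\Sigma$ be the graph of $u=U_{\varphi,1}$, with position vector $X$ and future unit normal $\nu$. For $q\in\mathcal D_\varphi$ put $\eta=-\langle X-q,\nu\rangle$. Then $\eta\le1$, and*
$$\eta^k\,\kappa_{\max}\le C(n)\qquad\text{on }\{\eta>0\}.$$

*Proof.* **Step 1: the cutoff.** Write $q=(x_q,q_{n+1})$. By (3), the point $q+\nu$ lies above $\Sigma$. By convexity it lies above the tangent plane at $X$, which says that $\eta\le1$. If $k=1$ then $\kappa_{\max}\le n$ and we are done. Assume from now on that $k\ge2$.

Put $g(r)=u(x_q+r\xi)$. Above the point $x_q+r\xi$, the function $\eta$ has the sign of $g(r)-rg'(r)-q_{n+1}$. By convexity and Lemma 1,
$$g(r)-rg'(r)\le2g(r/2)-g(r)\longrightarrow x_q\cdot\xi-\varphi(\xi)\le V_\varphi(x_q)<q_{n+1}.$$
The convergence is uniform in $\xi$, by Dini's theorem applied to $g(r)-r$. Hence $\{\eta\ge0\}$ is compact.

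We may assume that $\{\eta>0\}$ is nonempty. Then $\eta^k\kappa_{\max}$ attains a positive maximum $m$ on it. If $\kappa_{\max}\le K$ at the maximum point, then $m\le K$. So assume that $\kappa_{\max}>K$ there. At that point choose an orthonormal frame in which the second fundamental form is $h_{ij}=\kappa_i\delta_{ij}$, with
$$\kappa_1=\dots=\kappa_\mu>\kappa_{\mu+1}\ge\dots\ge\kappa_n>0 .$$
Put $L=\sum_i\sigma^i\nabla_i\nabla_i$ and $Q=\sum_i\sigma^i\kappa_i^2$.

The identities $\nabla_i\nabla_jX=h_{ij}\nu$ and $\nabla_i\nu=\sum_jh_{ij}e_j$, the Codazzi equations, and $\nabla\sigma_k=0$ give
$$L\eta=Q\eta-k\sigma_k .$$
The smooth function $\psi=m\eta^{-k}$ satisfies $\psi\ge\kappa_{\max}$, with equality at our point. There,
$$\frac{L\psi}\psi=-kQ+\frac{k^2\sigma_k}\eta+\Big(1+\frac1k\Big)\sum_i\frac{\sigma^i\psi_i^2}{\psi^2}. \tag{10}$$

**Step 2: a lower bound for $L\psi$.** The tensor $\psi\delta_{ij}-h_{ij}$ is nonnegative, and its kernel at our point is spanned by $e_1,\dots,e_\mu$. As in [BCD, Lemma 5], it follows that
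$$h_{abi}=\psi_i\delta_{ab}\quad(a,b\le\mu),\qquad \psi_{ii}\ge h_{11ii}+2\sum_{p>\mu}\frac{h_{1pi}^2}{\kappa_1-\kappa_p}. \tag{11}$$
To see the inequality, use a parallel frame along the geodesic in the direction $e_i$, with arclength $s$. Evaluate the tensor on $e_1+s\sum_{p>\mu}h_{1pi}(\kappa_1-\kappa_p)^{-1}e_p$ and expand to second order.

Put $\zeta_i=h_{ii1}$. Then $\sum_i\sigma^i\zeta_i=0$ and $\zeta_1=\psi_1$. For $1<a\le\mu$, the Codazzi equations and (11) give $\psi_a=h_{1a1}=0$ and $\zeta_a=h_{1aa}=0$.

The commutation formula in $\mathbb R^{n,1}$ is
$$h_{11ii}=h_{ii11}+\kappa_1\kappa_i^2-\kappa_1^2\kappa_i .$$
Differentiating (1) twice gives
$$\sum_i\sigma^ih_{ii11}=-D^2\sigma_k(\zeta,\zeta)+\sum_{i\ne j}\frac{\partial^2\sigma_k}{\partial\kappa_i\partial\kappa_j}h_{ij1}^2\ \ge\ -D^2\sigma_k(\zeta,\zeta)+2\sum_{p>\mu}\frac{\sigma^p-\sigma^1}{\kappa_1-\kappa_p}\,\psi_p^2 .$$
Multiply the inequality in (11) by $\sigma^i$ and sum over $i$, keeping only the terms $i=1$ and $i=p$ of the double sum. With the last two formulas, this gives
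$$L\psi\ge-D^2\sigma_k(\zeta,\zeta)+2\sum_{p>\mu}\frac{\sigma^p(\zeta_p^2+\psi_p^2)}{\kappa_1-\kappa_p}+Q\kappa_1-k\sigma_k\kappa_1^2 .$$
Since $\kappa_1-\kappa_p\le\kappa_1=\psi$, inequality (7) yields
$$\frac{L\psi}\psi\ge\Big(1+\frac1k\Big)\sum_i\frac{\sigma^i\psi_i^2}{\psi^2}+Q-k\sigma_k\kappa_1. \tag{12}$$

**Step 3: conclusion.** The gradient terms in (10) and (12) cancel. Using $Q\ge\sigma^1\kappa_1^2$ and (6), we get
$$\frac{k^2\sigma_k}{\eta}\ge(k+1)Q-k\sigma_k\kappa_1\ge\frac12\sigma_k\kappa_1 .$$
Therefore $m=\eta^k\kappa_1\le\eta\kappa_1\le2k^2$. ∎

**Proof of Theorem A(3).** By scaling we may take $\tau=1$. Let $X\in\Sigma_1$ lie above $x$. Choose $q\in\mathcal D_\varphi$ in the past of $X$, at Lorentzian distance greater than some $d>0$.

Use the approximations (5). For large $j$ we have $q\in\mathcal D_{\varphi_j}$. Over a fixed small ball about $x$, the points $X_j$ of the $j$-th graph have $X_j-q$ in a fixed compact set of future timelike vectors of length at least $d$. The reverse Cauchy–Schwarz inequality and Proposition 6 give
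$$d\le-\langle X_j-q,\nu_j\rangle\le1 .$$
The upper bound confines $\nu_j$ to a compact set, so the graphs are uniformly spacelike over the ball. The lower bound gives $0<\kappa_i\le C(n)d^{-k}$.

Since $H_k=1$, the curvatures stay in a compact subset of $\Gamma_k$. The equation $F(Du,D^2u)=1$ is therefore uniformly elliptic along these solutions, and it is concave in $D^2u$. The Evans–Krylov and Schauder estimates give smooth convergence near $x$. The limit is a smooth solution of an analytic elliptic equation, so it is analytic. Finally, $d$ can be taken arbitrarily close to $T(X)$. ∎

## 6. The foliation and the classical solutions

**Proof of Theorem A(4).** Write $V=V_\varphi$, $U_\tau=U_{\varphi,\tau}$ and $m=\operatorname{rank}\varphi$. Let $W$ be the direction space of the affine hull of $\{\varphi<\infty\}$, and let $\pi$ be the orthogonal projection onto $W$. Let $p$ be the barycentre of $m+1$ affinely independent points of $\{\varphi<\infty\}$. Then $V(x)-p\cdot x$ depends only on $\pi x$, and it is at least $c|\pi x|-C$ for some constants $c,C>0$.

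Suppose that $m<k$. A test function touching $V$ from below has nonpositive Hessian on $W^\perp$, so $F=0$ there by (F3). Thus $V$ is a weak solution, and $U_\tau=V$.

Now suppose that $m\ge k$. We first show that $V$ is not a supersolution for any $\tau$. For $0<\delta<\min(c,1-|p|)$, a vertical translate $f$ of $p\cdot x+\delta\sqrt{1+|\pi x|^2}$ touches $V$ from below at some point $x_0$. It has $|Df|<1$, and $D^2f\ge0$ has rank $m$. Let $\ell$ be an affine function with $|D\ell|=1$ that supports $V$ at $x_0$. For any $\Lambda>0$, near $x_0$ we have
$$\tfrac12(f+\ell)+\Lambda(f-\ell)^2\le\max(f,\ell)\le V,$$
with equality at $x_0$. At $x_0$ the left side has gradient of norm less than one. Its Hessian is $\frac12D^2f+2\Lambda\,v\otimes v$, where $v=D(f-\ell)\neq0$. The corresponding value of $\sigma_k$ is affine in $\Lambda$, and by (F1) and (F3) it has positive slope. So $F\to\infty$ as $\Lambda\to\infty$.

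Hence $U_\tau\ne V$, and every $\Sigma_\tau$ is nonempty.

By (3), $V\le U_\tau\le V+\tau$. Since $U_\tau(x)$ is convex in $\tau$, it is continuous and nondecreasing in $\tau$. At a point where $U_1>V$, convexity also gives $U_\tau\to\infty$ as $\tau\to\infty$. The Lipschitz bound extends this to all points. So every $X\in\mathcal D_\varphi$ lies on some $\Sigma_\tau$.

If $X$ lay on both $\Sigma_\tau$ and $\Sigma_{\tau'}$ with $\tau<\tau'$, then $U_{\tau'}$ would touch $U_\tau$ from above at a smooth spacelike point. This would give $1/\tau'\ge1/\tau$, which is false. Thus $X$ determines a unique value $\tau(X)$.

For $X\in\mathcal D_\varphi$, we have $\tau(X)\ge s$ if and only if $x_{n+1}\ge U_s(x)$. By Theorem A(2), $\tau(\cdot)$ is concave, and hence continuous. It increases strictly along future causal curves, because $U_s$ is 1-Lipschitz and is spacelike along $\Sigma_s$. ∎

**Proof of Corollary B.** (1) An admissible spacelike solution $u$ is a weak solution, so $u=U_{\varphi_u,\tau}$. A null plane cannot touch a spacelike graph, so $u>V_u$ everywhere. Theorem A now gives convexity, uniqueness and the rank condition. It also bounds the curvatures when $\inf T>0$.

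Conversely, suppose that all $\kappa_i\le1/\delta$. Use an isometry to move a given point of the graph to the origin, with $Du(0)=0$. Each function $g(r)=u(r\xi)$ satisfies
$$g''\le\delta^{-1}(1-g'^2)\sqrt{1-|Du|^2}\le\delta^{-1}(1-g'^2)^{3/2}.$$
Integrating gives $g(r)\le\sqrt{\delta^2+r^2}-\delta$. By Lemma 1, $V_u(0)\le-\delta$. So $T\ge\delta$ at the given point.

(2) The scalar curvature is $-n(n-1)H_2$. If it is negative, then $\sigma_1^2\geq2\sigma_2>0$, so the hypersurface is 2-admissible after a time reversal if necessary. Part (1) gives injectivity and excludes wedges. Surjectivity is (E2). By uniqueness, the hypersurfaces in (E2) are the leaves in Theorem A(4). ∎

## 7. Proof of Theorem C

Both parts use graphs of the form $\sqrt{\rho(y)^2+|z|^2}$, where $\rho>0$ is spacelike. Their principal curvatures are those of the graph of $\rho$, together with $\omega/\rho$ repeated $\dim z$ times, where $\omega=(1-|D\rho|^2)^{-1/2}$.

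### Part 1

We first recall the semitrough (see [GJS, BaSc]). Let $\rho$ be a positive solution of
$$\rho'=\big(1-(1+\rho^k)^{-2/k}\big)^{1/2}.$$
The right side is less than one and is $O(\rho)$ near $\rho=0$, so $\rho$ is defined and positive on all of $\mathbb R$. Since $1-\rho'\le\rho^{-2}$, we can translate so that $\rho(y)-y\to0$ as $y\to+\infty$. Put
$$S(x)=\big(\rho(x_1)^2+x_2^2+\dots+x_k^2\big)^{1/2}.$$
Here $\omega=(1+\rho^k)^{1/k}$. The nonzero principal curvatures are $\omega/\rho$, repeated $k-1$ times, and $\rho''\omega^3=(\rho/\omega)^{k-1}$. Their product is one. After a dilation, $S$ is therefore an entire admissible spacelike solution of (1). By Lemma 1, $\varphi_S=0$ on the hemisphere
$$E_0=\{\xi\in\mathbb S^{n-1}:\ \xi_1\ge0,\ \xi_{k+1}=\dots=\xi_n=0\},$$
and $\varphi_S=+\infty$ elsewhere. Theorem 3 gives:

$(*)$ *If a weak solution $w$ satisfies $w\ge V_S$, then $w\ge S>V_S$.*

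By Theorem A(3), it suffices to show that $U_{\varphi,\tau}>V_\varphi$ everywhere. Suppose not. After a translation and a rotation, the graph passes through the origin and $\varphi(e_n)=0$.

Write $x=(y,x_n)$ and $x_\pm=x_{n+1}\pm x_n$. Use the stereographic coordinate $z\in\mathbb R^{n-1}$ given by $\xi=(2z,1-|z|^2)/(1+|z|^2)$, and put $\psi(z)=(1+|z|^2)\varphi(\xi)$. On the graph, the inequality $x_{n+1}\ge x\cdot\xi-\varphi(\xi)$ reads
$$\ell_z:=x_--2z\cdot y+|z|^2x_+\ge-\psi(z).$$
Apply the boost $(x_-,y,x_+)\mapsto(x_-/\lambda,\,y,\,\lambda x_+)$. The image is the graph of a weak solution through the origin. On it, $\ell_z\ge-\psi(\lambda z)/\lambda$ for all $z$.

As $\lambda\to0$, a subsequence converges to a weak solution through the origin. By the $C^1$ hypotheses, its graph satisfies $\ell_z\ge-d\psi_0(z)$ for all $z$ in the tangent cone of $E$ at $z=0$. This cone contains a closed half-space $P$ of a $(k-1)$-dimensional linear subspace.

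Write $d\psi_0(z)=-2z\cdot y_0$ on $P$, and translate the graph by $y_0$. We obtain a weak solution $w$ whose graph satisfies $\ell_z\ge0$ for all $z\in P$, and on which $\ell_0$ vanishes at some point. The closure of the set of directions corresponding to $P$ is a rotated copy of $E_0$. After this rotation, $w\ge V_S$ with equality somewhere. This contradicts $(*)$. ∎

### Part 2

Normalize so that $\tau=1/4$ and the disc is $\{|y|\le2,\ x_n=x_{n+1}=0\}$. Put
$$s=\sqrt{1+|y|^2},\qquad \theta=\frac{|y|^2}{s^2},\qquad \rho=\frac{(s-1)^2}{s},\qquad w(y,x_n)=\sqrt{\rho^2+x_n^2}.$$
We have $\rho\ge(|y|-2)_+$. The function $V_\varphi$ is 1-Lipschitz and vanishes on the disc, so $w\ge V_\varphi$. We claim that $w$ is a supersolution.

With primes denoting radial derivatives,
$$\rho'=\theta^{3/2},\qquad \rho''=3\theta s^{-3},\qquad \omega\le s,\qquad \rho\ge\theta^2s/4 .$$
In particular $w$ is 1-Lipschitz. There are three cases.

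- Where $y\ne0$, the graph is smooth and spacelike. It has $n-1$ principal curvatures in $(0,3\theta]$ and one in $(0,4\theta^{-2}]$. Since $k\ge3$ and $\theta<1$, every product of $k$ of them is at most $4^k$. So $F\le4$.
- Where $y=0$ and $x_n\neq0$, any test function has $|\partial_nf|=1$, so there is nothing to check.
- At the origin, $w(y,0)=O(|y|^4)$. The Hessian of a test function from below therefore has at most one positive eigenvalue, and $F=0$ by (F3).

Theorem 3 gives $U_{\varphi,\tau}(0)\le w(0)=0=V_\varphi(0)$. So the unique weak solution touches a null plane and is not spacelike.

It remains to check the examples. For $\varphi=8\tau|(\xi_1,\dots,\xi_{n-1})|$, we have $V_\varphi(y,0)=0$ when $|y|\le8\tau$. Suppose instead that $\{\varphi<\infty\}$ has an isolated point, which we take to be $e_n$. For any $r$, we then have $V_\varphi(y,x_n)=x_n-\varphi(e_n)$ when $|y|\le r$ and $x_n$ is large. This gives discs of every radius. ∎

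## 8. Proof of Theorem D

A *subsolution* of (2) is an upper semicontinuous function on $\mathbb R^n\times[0,\infty)$, 1-Lipschitz in $x$, such that $f_t\le G(Df,D^2f)$ wherever a $C^2$ function $f$ with $|Df|<1$ touches it from above at a positive time. Supersolutions are defined symmetrically, and a weak solution is both.

The hyperboloids $\sqrt{a(t)^2+|x|^2}$ solve (2). Hence
$$\bar u(y,t)=\inf_x\Big[u_0(x)+\sqrt{a(t)^2+|y-x|^2}\Big]$$
is a continuous supersolution, and $u_0\le\bar u\le u_0+a(t)$. Since $G\ge0$, the stationary function $u_0$ is a subsolution.

**Lemma 7.** *If $u\le\bar u$ is a subsolution and $w\ge u_0$ is a supersolution, then $u\le w$.*

*Proof.* Suppose that $(u-w)(x_0,t_0)=3\varepsilon>0$, and put $t_1=t_0+1$. With $f$ and $\chi$ as in Theorem 3, maximize
$$u(y,t)-w(x,s)-f(y-x)-\delta\chi(x)-\frac{(t-s)^2}\delta-\frac\varepsilon{t_1-t}$$
over $x,y\in\mathbb R^n$, $0\le t<t_1$ and $s\ge0$. The supremum is at least $\varepsilon$, and
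$$u(y,t)-w(x,s)\le\sqrt{a(t)^2+|y-x|^2}.$$
So the maximum is attained, at a point where
$$a(t)>\varepsilon,\qquad |y-x|\le a(t_1)^2/(2\varepsilon),\qquad (t-s)^2\le\delta\,a(t_1).$$
For small $\delta$, both $t$ and $s$ are positive. The slope $p=Df(y-x)$ stays in a compact subset of the unit ball.

Apply the theorem on sums in the space-time variables, and restrict the matrix inequality to spatial directions. This gives (4), so $M\le N$ and $M\le2I/\varepsilon$. With $b=2(t-s)/\delta$, we obtain
$$b+\varepsilon/t_1^2\le G(p,M),\qquad 0\le G\big(p-\delta D\chi(x),M-\delta I\big)\le b .$$
In particular $G(p,M)>0$, so $M$ is bounded by (F2). Letting $\delta\to0$ contradicts the continuity of $G$. ∎

**Existence.** Apply Perron's method [CIL, §4] between $u_0$ and $\bar u$. As in §3, the local modifications use spacelike test functions, so they preserve the Lipschitz bound. We obtain a function whose upper envelope is a subsolution and whose lower envelope is a supersolution. By Lemma 7, it is a continuous weak solution $u$.

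Comparing $u$ with its forward time translates shows that it is nondecreasing in $t$. Since $u_0\le u\le\bar u$, Lemma 1 gives $\varphi_{u(\cdot,t)}=\varphi_{u_0}$.

**Uniqueness.** Let $u$ be any solution as in the theorem, so that $u\ge u_0$. Fix $x$ and $t_1,\delta>0$, and consider
$$u(y,t)-u_0(x)-\sqrt{a(t)^2+|y-x|^2}-\frac\delta{t_1-t},\qquad 0\le t<t_1 .$$
This is negative at $t=0$ and near $t=t_1$. It is also negative for large $|y|$, by Lemma 1, because $u(\cdot,t)\le u(\cdot,t_1)$ and $V_{u(\cdot,t_1)}=V_{u_0}\le u_0$. It has no interior maximum, since the function subtracted from $u$ is a spacelike strict supersolution. Letting $\delta\to0$ gives $u\le\bar u$. Lemma 7 now gives uniqueness.

**Convergence.** The function $u^\lambda(x,t)=\lambda^{-1}u(\lambda x,\lambda^{1+\alpha}t)$ is the solution with initial data $u_0(\lambda x)/\lambda$. As $\lambda\to\infty$, its upper half-relaxed limit [CIL, §6] is a subsolution lying below the barrier $\bar u$ built from $C$. Its lower half-relaxed limit is a supersolution lying above $C$. By Lemma 7, $u^\lambda$ converges locally uniformly to the solution $v$ with initial data $C$.

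Since $C$ is homogeneous, uniqueness shows that $v$ is self-similar. Taking $\lambda=a(t)$ gives
$$\frac{u(a(t)x,t)}{a(t)}\longrightarrow v\Big(x,\frac1{1+\alpha}\Big).$$
If $C=|x|$, then $v=\sqrt{a(t)^2+|x|^2}$ by uniqueness, so the limit is the unit hyperboloid. In general the limit lies between $C$ and $C+1$, so it can be the hyperboloid only if $C=|x|$. ∎

## References

[BaSc] P. Bayard, O. Schnürer, *Entire spacelike hypersurfaces of constant Gauss curvature in Minkowski space*, J. Reine Angew. Math. 627 (2009).

[BS] P. Bayard, A. Seppi, *Entire hypersurfaces of constant scalar curvature in Minkowski space*, arXiv:2408.10042.

[BF] F. Bonsante, F. Fillastre, *The equivariant Minkowski problem in Minkowski space*, Ann. Inst. Fourier 67 (2017).

[BSS1] F. Bonsante, A. Seppi, P. Smillie, *Entire surfaces of constant curvature in Minkowski 3-space*, Math. Ann. 374 (2019).

[BSS2] F. Bonsante, A. Seppi, P. Smillie, *Complete CMC hypersurfaces in Minkowski (n+1)-space*, arXiv:1912.05477.

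[BCD] S. Brendle, K. Choi, P. Daskalopoulos, *Asymptotic behavior of flows by powers of the Gaussian curvature*, Acta Math. 219 (2017).

[CT] H. I. Choi, A. Treibergs, *Gauss maps of spacelike constant mean curvature hypersurfaces of Minkowski space*, J. Differential Geom. 32 (1990).

[CIL] M. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).

[GJS] B. Guan, H.-Y. Jian, R. Schoen, *Entire spacelike hypersurfaces of prescribed Gauss curvature in Minkowski space*, J. Reine Angew. Math. 595 (2006).

[GRW] P. Guan, C. Ren, Z. Wang, *Global C² estimates for convex solutions of curvature equations*, Comm. Pure Appl. Math. 68 (2015).

[Li] A.-M. Li, *Spacelike hypersurfaces with constant Gauss–Kronecker curvature in the Minkowski space*, Arch. Math. 64 (1995).

[RWX1] C. Ren, Z. Wang, L. Xiao, *Entire spacelike hypersurfaces with constant $\sigma_{n-1}$ curvature in Minkowski space*, arXiv:2005.06109.

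[RWX2] C. Ren, Z. Wang, L. Xiao, *The prescribed curvature problem for entire hypersurfaces in Minkowski space*, Anal. PDE 17 (2024), 1–40.

[T] A. Treibergs, *Entire spacelike hypersurfaces of constant mean curvature in Minkowski space*, Invent. Math. 66 (1982).

[WX1] Z. Wang, L. Xiao, *Entire spacelike hypersurfaces with constant $\sigma_k$ curvature in Minkowski space*, arXiv:2007.01495.

[WX2] Z. Wang, L. Xiao, *Entire spacelike constant $\sigma_k$ curvature hypersurfaces with prescribed boundary data at infinity*, arXiv:2107.03514.

[WX3] Z. Wang, L. Xiao, *Entire $\sigma_k$ curvature flow in Minkowski space*, arXiv:2207.04552.
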